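# Fourier decay and maximal averages over hypersurfaces: the two conjectures of Iosevich and Sawyer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stein, Iosevich and Sawyer conjectured that Fourier decay of order $\gamma\le 1/2$ for a smooth hypersurface measure in $\mathbb R^d$ implies $L^p$ boundedness of its maximal average for $p>1/\gamma$. We prove this for every $\gamma$ when $d\le5$, and in every dimension when $\gamma\le1/\lfloor d/2\rfloor$. We also disprove, for $d\ge18$, the companion conjecture of Iosevich and Sawyer that characterizes boundedness by integrability of the distance to hyperplanes.

## 1. Introduction

Let $\Sigma\subset\mathbb R^d$ be a smooth hypersurface, let $\mu=\psi\,d\sigma$ with $0\le\psi\in C_c^\infty(\Sigma)$, and put
$$\mathcal M_\mu f(x)=\sup_{t>0}\Big|\int f(x-ty)\,d\mu(y)\Big|.$$
Consider the Fourier decay condition and the slab condition
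$$|\hat\mu(\xi)|\le C|\xi|^{-\gamma},\tag{F$_\gamma$}$$
$$\mu\{x:|\omega\cdot x-c|\le h\}\le Ch^\gamma\qquad(|\omega|=1,\ c\in\mathbb R,\ h>0).\tag{S$_\gamma$}$$
For $0<\gamma<1$, (F$_\gamma$) implies (S$_\gamma$), because the slab has measure $\lesssim h\int_{|s|\le1/h}|\hat\mu(s\omega)|\,ds$. Greenblatt [G1] proved the converse for closed convex surfaces, and noted the resemblance to conditions in the work of Iosevich and Sawyer [IS]. That work poses two conjectures.

**Conjecture A** (Stein for $\gamma=1/2$; Iosevich–Sawyer). If (F$_\gamma$) holds with $0<\gamma\le1/2$, then $\mathcal M_\mu$ is bounded on $L^p$ for $p>1/\gamma$.

**Conjecture B** (Iosevich–Sawyer). Let $p>2$. Then $\mathcal M_\mu$ is bounded on $L^p$ for all $\psi$ if and only if $\operatorname{dist}(\cdot,H)^{-1/p}\in L^1_{\rm loc}(\Sigma)$ for every hyperplane $H$ not containing the origin.

### Previous results

- Iosevich [I] treated $d=2$. Ikromov, Kempe and Müller [IKM] treated finite type surfaces in $\mathbb R^3$ that are *transversal*, meaning that no tangent hyperplane contains the origin.
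- For $d\ge4$, sharp results cover special classes. These include surfaces with a nonvanishing principal curvature [So], convex surfaces that are of finite line type [IS] or analytic [IU], surfaces satisfying Newton polyhedron conditions [G3], and polynomial graphs in $\mathbb R^4$ with identically zero Gaussian curvature [IT].
- For general finite type hypersurfaces, S. Oh [O] proved Conjecture A at $\gamma=1/2$, and obtained boundedness for sufficiently large $p$ when $\gamma<1/2$.

To my knowledge, Conjecture A was not known for general hypersurfaces for any pair $(d,\gamma)$ with $d\ge4$ and $\gamma<1/2$.

### New results

**Theorem 1.** If (F$_\gamma$), or merely (S$_\gamma$), holds with $0<\gamma\le1/2$, then $\mathcal M_\mu$ is bounded on $L^p(\mathbb R^d)$ for
$$p>\max\{1/\gamma,\ \lfloor d/2\rfloor\}.$$
Thus Conjecture A is true for $d\le5$, and is true in every dimension for $\gamma\le1/\lfloor d/2\rfloor$.

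No convexity, analyticity or transversality is assumed.

**Theorem 2.** Conjecture B is false for every $d\ge18$, even for transversal polynomial graphs.

Let $p(\mu)$ be the infimum of the exponents for which $\mathcal M_\mu$ is bounded, and let $\gamma(\mu)$ be the supremum of the exponents in (S$_\gamma$).

**Corollary 3.** Let $\Sigma$ be transversal.

1. We have $1/\gamma(\mu)\le p(\mu)\le\max\{1/\gamma(\mu),2,\lfloor d/2\rfloor\}$. In particular, for $d\le5$ we have $p(\mu)=1/\gamma(\mu)$ whenever either number exceeds $2$.
2. If $\Sigma$ is the real analytic boundary of a bounded domain, Conjecture B holds for $p>d$.

I do not settle Conjecture A when $d\ge6$ and $1/\lfloor d/2\rfloor<\gamma<1/2$.

### Method

We prove an estimate for all semialgebraic measures satisfying a slab condition. Section 3 bounds $\int|u|^{2p-2}w^{2-p}$, where $u$ is a frequency piece of the average and $w$ is an average over a thickened measure. Thickening preserves the slab condition, so this bound improves itself. Section 4 constructs coordinates in which only decoupling for curves is needed. The dimension enters only there.

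The weighted inequality is a relative of refined decoupling [GIOW]. Refined decoupling is also used, in a different argument, in the recent sharp maximal theorem for nondegenerate curves [GOS]. The localization of leading coefficients follows an idea of [PS]. Differentiating a family of highly tangent hyperplanes is a device from algebraic geometry; compare [EKL].

## 2. The semialgebraic statement

Fix $n=\max\{2,\lfloor d/2\rfloor\}$ and a real number $p\ge n$. Note that $d\le2n+1$.

The complexity of a semialgebraic set or map bounds the number and degrees of its defining polynomials, but not their coefficients. We use the standard uniform facts [BCR]: first-order definitions preserve bounded complexity, choices can be made semialgebraically, and semialgebraic functions are piecewise $C^m$ and piecewise monotone on lines.

Let $M_\nu$ denote the maximal operator of a measure $\nu$ with $t$ restricted to $[1,2]$. Fix $\varphi\asymp(1+|x|)^{-d-1}$ with integral one and Fourier support in the unit ball. Put $\varphi_\delta=\delta^{-d}\varphi(\cdot/\delta)$ and
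$$\mathcal N_\delta(\nu)=\sup_{0\le g\le1}\frac{\|M_\nu(\varphi_\delta*g)\|_p}{\|g\|_1^{1/p}}.$$
This quantity is monotone and subadditive in $\nu$. It is unchanged if $\nu$ and $\delta$ are dilated together, and changes by a bounded factor if mass is moved by $O(\delta)$. For $\nu$ supported in the unit ball, sampling $O(1/\delta)$ values of $t$ gives
$$\mathcal N_\delta(\nu)\lesssim\delta^{-1/p}\|\nu\|.\tag{2.1}$$

Call $\nu$ *$\delta$-admissible* if $\nu=a\,\Gamma_*(\mathrm{Leb}|_S)$, where $0<a\le1$, the set $S\subset[0,1]^k$ and the map $\Gamma:S\to B(0,1)\subset\mathbb R^d$ are semialgebraic, and
$$\nu\{|\omega\cdot x-c|\le h\}\le h^{1/p}\qquad(|\omega|=1,\ c\in\mathbb R,\ h\ge\delta).\tag{2.2}$$
The number $k$ of parameters is arbitrary.

**Proposition 4.** For $\delta$-admissible $\nu$ and every $\epsilon>0$, we have $\mathcal N_\delta(\nu)\le C\delta^{-\epsilon}$. Here $C$ depends only on $\epsilon,p,d,k$ and the complexity.

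Let $\mathfrak e$ be the infimum of the $\epsilon>0$ for which this bound holds for all $k$ and all complexities. By (2.1), $0\le\mathfrak e\le1/p$. We shall prove $\mathfrak e\le\mathfrak e/2$. Throughout, $\delta$ may be assumed small.

### Good patches

Write $\mathbf Q=[-2,2]^k$, $\mathbf Q_1=[-1,1]^k$, $z=(z_1,z')$ and $\Delta_\rho z=(\rho z_1,z')$.

Polynomials $R(z)$ are taken modulo constants. We write $R_j$ for the homogeneous part of degree $j$, and define $R_{\le j}$ and $R_{<j}$ accordingly. The norm $|R|$ is a rotation invariant Euclidean norm in which the homogeneous parts are orthogonal. For a form $F$, let $\tau(F)$ be the second largest singular value of $e\mapsto\partial_eF$, with $\tau=0$ if $k=1$. It vanishes exactly on multiples of powers of linear forms.

A polynomial map $G:\mathbf Q\to B(0,2)$ is *$(L,\rho)$-good* if, for all $y\in\mathbf Q$ and $|\xi|\le1/\delta$, the polynomial $R(z)=\xi\cdot G(y+\Delta_\rho z)$ satisfies
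$$|R|\le L\big(1+|R_{\le n}|+\tau(R_{n+1})\big).\tag{2.3}$$

## 3. The estimate for a good patch

**Proposition 5.** Let $G$ be $(L,\rho)$-good of degree at most $D$, with $L\ge1$ and $\delta^3\le\rho\le1$. Suppose $0<a\le1$ and $aG_*(\mathrm{Leb}|_{\mathbf Q})$ satisfies (2.2) up to a constant. Then for every $\epsilon>0$,
$$\mathcal N_\delta\big(aG_*(\mathrm{Leb}|_{\mathbf Q_1})\big)\lesssim_\epsilon L^5\delta^{-\mathfrak e/2-\epsilon}.$$

In this section $\kappa=\delta^\epsilon$ and $q=2p-2$. We write $X\lessapprox Y$ for $X\le C_\epsilon\delta^{-C\epsilon}Y$, where $C$ depends only on $p,d,k,D$. Since $\epsilon$ is arbitrary, such losses are acceptable.

### 3.1. Weighted decoupling

For functions $u$ and $w\ge0$ on $\mathbb R^d$, define
$$\mathcal E(u,w)=\int|u|^qw^{2-p}\,dx.$$
All our pairs satisfy $|u|^2\lesssim w$, and the integrand is taken to be zero where $w=0$. The integrand is jointly convex and homogeneous of degree $p$. Hölder's inequality gives
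$$\Big(\sum x_l^2\Big)^{p-1}\Big(\sum W_l\Big)^{2-p}\le\sum x_l^qW_l^{2-p}.\tag{3.1}$$
Together with Cauchy–Schwarz, this gives
$$\mathcal E\Big(\sum_{l=1}^mu_l,\sum_{l=1}^mw_l\Big)\le m^{p-1}\sum_l\mathcal E(u_l,w_l).\tag{3.2}$$

We use the decoupling theorem of [BDG] in the following form. Let $\kappa\le K^{-m}$. Suppose $U_1,\dots,U_K$ on $\mathbb R^m$ have Fourier supports within $O(\kappa)$ of the consecutive arcs of parameter length $1/K$ of the curve $(s,\dots,s^m)$. Then for every $N'$,
$$\int_{|v|\le1/\kappa}\Big|\sum U_l\Big|^q\lesssim K^{\epsilon+(q-m(m+1))_+/2}\Big(\sum_l\Big(\int\frac{|U_l|^q\,dv}{(1+\kappa|v|)^{N'}}\Big)^{2/q}\Big)^{q/2}.\tag{3.3}$$

Let $H(r)=\max_{0\le j\le D}h_jr^j$ with $h_j>0$, and let $j(r)=rH'(r)/H(r)$. This is a nondecreasing step function. Call $r$ *regular of degree $j$* if $h_ir^i\le\kappa H(r)$ for all $i\ne j$.

**Lemma 6.** Let $u_s,w_s$ be indexed by an interval $I_0$ of length $\asymp1$, and put $\mathcal E(I)=\mathcal E(\int_Iu_s\,ds,\int_Iw_s\,ds)$. Suppose that for each regular $r\le1$ of degree $j\ge2$ there is a polynomial curve $\Theta$ of degree at most $D$ such that, for $s\in I_0$ and $1\le i\le D$:

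(a) $r^i\xi\cdot\Theta^{(i)}(s)=\mathbf 1_{i=j}+O(\kappa)$ on the support of $\hat u_s$;

(b) $w_s(x+v\kappa^{-1}r^i\Theta^{(i)}(s))\lesssim(1+|v|)^Nw_s(x)$ for all $v\in\mathbb R$, with a fixed $N$.

Then for $\delta^3\le r_1\le1$ there is a partition of $I_0$ into intervals $J$ of length $\asymp r_1$ with
$$\mathcal E(I_0)\lessapprox\exp\Big(\int_{r_1}^1\big(p-\max\{j(r),1\}\big)_+\frac{dr}r\Big)\sum_J\mathcal E(J).$$

*Proof.* Put $K=\lfloor\kappa^{-1/D}\rfloor$. Let $I$ have regular length $r\le 1$ of degree $j$, and split it into $K$ equal intervals $J$. We claim that
$$\mathcal E(I)\lesssim K^{\epsilon+(p-\max\{j,1\})_+}\sum_J\mathcal E(J).\tag{3.4}$$
For $j\le1$ this is (3.2).

For $j\ge2$, fix $s_*\in I$ and put $V_i=r^i\Theta^{(i)}(s_*)$ for $1\le i<j$. By (a) and Taylor's formula, on the support of $\hat u_s$ we have
$$\xi\cdot V_i=\frac{((s_*-s)/r)^{j-i}}{(j-i)!}+O(\kappa).$$
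Write $u_J,w_J$ for the integrals over $J$. For each $x$, (3.3) applies with $m=j-1$ to $U_J(v)=u_J(x+\sum v_iV_i)$. Apart from $\epsilon$, its exponent is $(p-1-j(j-1)/2)_+\le(p-j)_+$.

Multiply by $w_I(x)^{2-p}$ and apply (3.1) with weights $w_J(x)$. By (b) and Taylor's formula, $w_J(x)$ and $w_J(x+\sum v_iV_i)$ differ by at most a fixed power of $1+\kappa|v|$, up to a constant. For large $N'$ we may therefore move the weights inside the $v$-integrals. Integrating in $x$ proves (3.4).

Now iterate. There are $O_\epsilon(1)$ steps. An irregular scale lies within a factor $1/\kappa$ of one of the at most $D$ break points of $H$, so only $O_D(1)$ steps are irregular. Use (3.2) at those steps and at the first and last steps, at total cost $\kappa^{-O(1)}$. ∎

### 3.2. Proof of Proposition 5

Let $f=\varphi_\delta*g$ with $0\le g\le1$. Choose $0\le\zeta\le1$ in $C_c^\infty(\mathbf Q)$, equal to one on $\mathbf Q_1$. It suffices to bound the maximal average of $f$ over $aG_*(\zeta\,dy)$. Split $f$ into $O(\log(1/\delta))$ Littlewood–Paley pieces. Frequencies $|\xi|\lesssim1$ are harmless, so fix a piece $f_\lambda$ with $|\xi|\asymp\lambda\ge1$.

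**Step 1: freezing the derivatives of the phase.** Put $P_\xi=\xi\cdot G$. Take a smooth partition of unity $\{\chi_b\}$ on $\mathbb R$, where $\chi_b$ is a bump adapted to $|s-b|\le\kappa\max(1,|b|)$. For a tuple $b=(b_\beta)_{1\le|\beta|\le D}$ put
$$\chi(y,\xi)=\prod_\beta\chi_{b_\beta}(\partial^\beta P_\xi(y)),\qquad B_\beta=\max(1,|b_\beta|),\qquad B_0=1.$$
Only $\lessapprox1$ tuples occur, so fix one. Define $\hat f_y=\chi(y,\cdot)\hat f_\lambda$ and
$$u(x,t)=\int\zeta(y)f_y(x-tG(y))\,dy.$$

For each coordinate $l$, let $\ell_l$ be the minimum of $1$ and the ratios $B_\beta/B_{\beta+e_l}$ with $1\le|\beta|<D$. On the support of $\chi$ we have $|\partial_l^m\partial^\beta P_\xi|\lesssim B_\beta\ell_l^{-m}$ for $\beta\ne0$.

Suppose $B_{e_l}\ell_l>\kappa^{-2}$. Then each integration by parts in $y_l$ gains a factor $\kappa$. Hence the multipliers of $u$ and $\partial_tu$ are $O(\delta^{10})$ for $t\in[1,2]$. Plancherel and $|u|\lesssim1$ give $\int\sup_t|u|^p\lesssim\|g\|_1$, and we discard the tuple. For the remaining tuples,
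$$\ell_l\le\kappa^{-2}B_\beta/B_{\beta+e_l}\quad\text{for all }|\beta|<D,\text{ including }\beta=0.\tag{3.5}$$

If a polynomial $F$ in one variable satisfies $|F/F'|\lesssim\ell$ at a point, that point is within $O(\ell)$ of a complex root. Applying this to the derivative $\partial^\beta P_\xi$ that defines $\ell_l$ gives:
$$\text{each }y_l\text{-fibre of }\{y\in\mathbf Q:\chi(y,\xi)\ne0\}\text{ has measure }O(\ell_l).\tag{3.6}$$

**Step 2: the weight.** For $v=(v_0,(v_\beta))$ with $v_0\in\mathbb R^d$ and $v_\beta\in\mathbb R$, put
$$T_yv=\frac{v_0}\lambda+\sum_\beta v_\beta\frac{\partial^\beta G(y)}{\kappa B_\beta},\qquad W_y(x)=\int\frac{f(x-T_yv)}{(1+|v|)^N}\,dv,$$
with $N$ large. Fourier inversion of the cutoffs gives $|f_y|\lesssim W_y\lesssim1$, and so $|f_y|^2\lesssim W_y$. Also
$$W_y(x+T_yv)\le(1+|v|)^NW_y(x).\tag{3.7}$$
Let $w(x,t)=\int\zeta(y)W_y(x-tG(y))\,dy$. We claim that
$$a\Big\|\sup_{1\le t\le2}w\Big\|_p\lessapprox\delta^{-\mathfrak e}\|g\|_1^{1/p}.\tag{3.8}$$

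Let $\nu_m$ be the image under $(y,v)\mapsto G(y)+T_yv$ of $a\,dy$ on $\mathbf Q$ times the uniform probability measure on the centred $v$-cube of side $2^m$. Then $a\sup_tw\lesssim\sum_{m\ge0}2^{-10m}M_{\nu_m}f$.

For fixed $y$, the law of $\omega\cdot T_yv$ is symmetric and unimodal. Hence, for $h\ge\delta$,
$$\nu_m\{|\omega\cdot x-c|\le h\}\lesssim a\int_{\mathbf Q}\min\Big(1,\frac h{|\omega\cdot G-c|}\Big)dy\lesssim\sum_{i\ge0}2^{-i}(2^ih)^{1/p}\lesssim h^{1/p}.$$
The support of $\nu_m$ has radius at most $R_m=C2^m/\kappa$. After dilation by $1/R_m$ and multiplication by $cR_m^{-1/p}$, it is $(\delta/R_m)$-admissible of bounded complexity. Therefore $\mathcal N_\delta(\nu_m)\lesssim R_m^{1/p}(R_m/\delta)^{\mathfrak e+\epsilon}$. Summing in $m$ proves (3.8).

**Step 3: reduction to a fixed time.** Put
$$H(r)=\max_{|\beta|\le D}B_\beta r^{\beta_1},\qquad\mathfrak s=\sup_{0<r\le1}\frac{r^p}{H(r)}.$$
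We may assume that $\chi(y,\xi)\ne0$ for some $y\in\mathbf Q$ and $\xi\in\operatorname{supp}\hat f_\lambda$. Then $P_\xi$ varies by $O(H(r))$ on the strip of width $r$ in the first coordinate through $y$. The slab condition gives $(ar)^p\lesssim H(r)/\lambda$, that is, $a^p\mathfrak s\lesssim1/\lambda$.

Steps 4–6 prove, uniformly in $t\in\mathbb R$, that
$$\mathcal E(u(\cdot,t),w(\cdot,t))\lessapprox L^5\mathfrak s\|f\|_2^2.\tag{3.9}$$
Assume this for now. In the variable $t$, the function $u$ has spectrum in $[-C\lambda,C\lambda]$, so
$$|u(x,t)|^q\lesssim\lambda\int|u(x,t')|^q(1+\lambda|t-t'|)^{-N'}dt'.$$
By (3.7), $w(x,t')\lesssim(1+\lambda|t-t'|)^Nw(x,t)$. It follows that
$$a^p\int\sup_{1\le t\le2}|u|^qw^{2-p}\,dx\lessapprox L^5\lambda a^p\mathfrak s\|f\|_2^2\lesssim L^5\|g\|_1.$$
Hölder's inequality gives
$$\int\sup_t|u|^p\le\Big(\int\sup_t|u|^qw^{2-p}\Big)^{p/q}\Big(\int\sup_tw^p\Big)^{(p-2)/q}.$$
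Since $(p-2)/q\le1/2$, the proposition follows from these bounds and (3.8).

**Step 4: decoupling into strips.** By (3.2), we may restrict $y'$, in both $u$ and $w$, to a cube $Q'$ of side $\kappa$ with centre $y_0'$. Put
$$E_\xi=\{y\in[-2,2]\times Q':\chi(y,\xi)\ne0\}.$$
Apply Lemma 6 with $s=y_1$, where $u_s,w_s$ are the integrals over $y'\in Q'$.

To check its hypotheses, let $r\le1$ be regular of degree $j\ge2$. Choose $\alpha=(j,\alpha')$ with $B_\alpha r^j=H(r)$. Since $H(r)\ge1/\kappa$, we have $B_\alpha=|b_\alpha|$. Take
$$\Theta(s)=\frac{\partial^{(0,\alpha')}G(s,y_0')}{b_\alpha r^j}.$$
For $y=(s,y')$, Taylor's formula gives
$$r^i\Theta^{(i)}(s)=\sum_{\beta'\ge\alpha'}\frac{(y_0'-y')^{\beta'-\alpha'}}{(\beta'-\alpha')!}\,\frac{r^i\,\partial^{(i,\beta')}G(y)}{b_\alpha r^j}.$$
Regularity and $|y'-y_0'|\lesssim\kappa$ give (a). The inequality $r^i/H(r)\le1/B_{(i,\beta')}$ and (3.7) give (b).

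Put $H_0=H(\rho)$, and let $r_0$ be the largest $r\in[\rho,1]$ with $H(r)=H_0$. Then $j(r)=0$ on $(\rho,r_0)$ and $j(r)\ge1$ on $(r_0,1)$. Since $j(r)$ is monotone, the cost of passing to strips of width $\asymp\rho$ is
$$\Big(\frac{r_0}\rho\Big)^{p-1}\frac{H_0}{r_0^p}\sup_{r_0\le r\le1}\frac{r^p}{H(r)}\le\frac{\mathfrak sH_0}{r_0\rho^{p-1}}.\tag{3.10}$$

**Step 5: decoupling along lines in a strip.** Parametrize a strip by $y=y_*+\Delta_\rho z$ with $|z|\lesssim1$. Put
$$\tilde H(r)=\max_\beta B_\beta\rho^{\beta_1}r^{|\beta|},$$
so that $\tilde H(1)=H_0$. By the polynomial sublevel set estimate, there is a unit vector $e$ such that, for all $1\le j\le D$,
$$c_j:=\sum_{|\beta|=j}\frac{j!}{\beta!}b_\beta\rho^{\beta_1}e^\beta\quad\text{satisfies}\quad|c_j|\asymp\max_{|\beta|=j}|b_\beta|\rho^{\beta_1}.$$
Foliate by lines in the $z$-direction $e$, extending the integrands by zero outside the strip. By convexity and homogeneity, $\mathcal E$ of the strip is at most $C\rho^p$ times the integral of $\mathcal E$ over the lines.

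On a line $y(s)$, Lemma 6 applies with $\tilde H$ and $\Theta(s)=G(y(s))/(c_jr^j)$. Indeed $|c_j|r^j\asymp\tilde H(r)$ at a regular scale of degree $j\ge2$, and then (a) and (b) follow from the chain rule and (3.7).

Stop at the largest $s_0\le1$ with $\tilde H(s_0)=1$; note that $s_0\gtrsim\delta$. Put
$$\theta=\max\Big\{s_0,\ H_0^{-1}\max_{|\beta|\le n}B_\beta\rho^{\beta_1}\Big\}.$$
Goodness implies $\tilde H(r)\gtrsim H_0r^{n+1}/L$ for $r\le1$. Hence $\tilde H(r)\gtrsim\theta H_0r^n/L$ for $s_0\le r\le1$. As $p\ge n$, the cost of this stage is
$$s_0^{-p}\sup_{s_0\le r\le1}\frac{r^p}{\tilde H(r)}\lesssim\frac L{s_0^p\,\theta H_0}.$$

On a final segment $J$ we have $|u_J|^2\lesssim s_0w_J$. By Plancherel,
$$\mathcal E(J)\lesssim s_0^{p-2}\|u_J\|_2^2\lesssim s_0^{p-1}\int|\hat f_\lambda(\xi)|^2\,|\{s\in J:y(s)\in E_\xi\}|\,d\xi.$$
Sum over segments, lines and strips, and use (3.10). The contribution of $Q'$ is
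$$\lessapprox\frac{L\mathfrak s}{r_0s_0\theta}\int|\hat f_\lambda(\xi)|^2|E_\xi|\,d\xi.$$

**Step 6: the size of $E_\xi$.** To prove (3.9), it remains to show that
$$|E_\xi|\lessapprox L^4r_0s_0\theta.\tag{3.11}$$

If $s_0<1$, choose $\beta\ne0$ with $B_\beta\rho^{\beta_1}s_0^{|\beta|}=1$. Considering $|\beta|\le n$ and $|\beta|>n$ separately gives
$$1\le H_0s_0\theta.\tag{3.12}$$
Choose $l$ with $\beta_l\ge1$. Then $B_{\beta-e_l}/B_\beta$ is at most $\rho s_0$ if $l=1$, and at most $s_0$ otherwise. By (3.5) and (3.6), the $z_l$-fibres of $E_\xi$ in a strip have measure $\lessapprox s_0$. If $s_0=1$, this conclusion and (3.12) are trivial.

We next show that the part of $E_\xi$ in one strip is covered, in $z$-coordinates, by $O(L^4\theta^{2-k})$ balls of radius $\theta$. This is trivial unless $\theta\le cL^{-2}$ with $c$ small. In that case (2.3) gives $\tau(R_{n+1})\gtrsim H_0/L$ at every point of $E_\xi$. So at each such point, two of the $n$th order $z$-derivatives $F_1,F_2$ of $P_\xi/H_0$ satisfy
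$$|F_1|+|F_2|\lesssim\theta,\qquad\Big|\frac{\partial(F_1,F_2)}{\partial(z_i,z_{i'})}\Big|\gtrsim L^{-2}$$
for some $i,i'$. The derivatives of $F_1,F_2$ are bounded, so these inequalities persist within distance $\theta$. Bézout's theorem and a change of variables on coordinate planes show that they define a set of measure $O(L^2\theta^2)$. This proves the covering claim.

Combining the covering with the fibre bound, $E_\xi$ has measure $\lessapprox L^4\rho s_0\theta$ in each strip. This gives (3.11) if $r_0=1$. If $r_0<1$, there is $\alpha$ with $\alpha_1\ge1$ and $B_\alpha r_0^{\alpha_1}=H_0$.

- If $\alpha=e_1$, then (3.5), (3.6) and (3.12) give $|E_\xi|\lessapprox1/B_{e_1}=r_0/H_0\le r_0s_0\theta$.
- Otherwise put $F(s)=\partial^{\alpha-e_1}P_\xi(s,y_0')$. For $y\in E_\xi$, Taylor expansion in $y'$ gives $|F(y_1)|\lesssim r_0B_\alpha$ and $|F'(y_1)|\asymp B_\alpha$. So $y_1$ is within $O(r_0)$ of a root of $F$, and $E_\xi$ meets only $O(r_0/\rho)$ strips.

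In both cases (3.11) follows. ∎

## 4. Construction of good patches

**Lemma 7.** Let $F:\mathbf Q\to[-1,1]$ be semialgebraic of bounded complexity, fix $m$, and let $K$ be large. For all $y\in\mathbf Q_1$ outside a set of measure $O(1/K)$, the function $F$ is $C^m$ on $B(y,1/K)$ and satisfies $|\partial^\alpha F|\le K^{|\alpha|}$ there for $|\alpha|\le m$.

*Proof.* The function $F$ is $C^m$ off a semialgebraic set of lower dimension. It has bounded variation on coordinate lines, so $|\{|\partial_iF|>K\}|\lesssim1/K$. Repeat with $\partial_iF/K$, set equal to zero on the exceptional set. We obtain a semialgebraic exceptional set of measure $O(1/K)$. Its $1/K$-neighbourhood also has measure $O(1/K)$, by the tube estimate [W] applied to its boundary. ∎

Fix $0<\epsilon<1/(10d)$, and let $A$ be a large constant depending only on $d$. Put
$$\Lambda_i=\delta^{-\epsilon A^{n-i}}\quad(n\le i\le d),\qquad m_0=2A^{d-n}/\epsilon+3.$$
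Thus $\Lambda_n=\delta^{-\epsilon}$ and $\Lambda_{i-1}=\Lambda_i^A$. Choose $K=\delta^{-c}$, with $c>0$ so small that $K^{4m_0}\le\delta^{-\epsilon}$ and $K^{4d}\le\Lambda_d$. **The exponent $c$ does not depend on degrees or complexities.** Implicit constants may depend on them.

For a polynomial map $G$, let $U_y$ be the space of polynomials $z\mapsto\xi\cdot G(y+\Delta_\rho z)$, modulo constants, with $\xi\in\mathbb R^d$. Its dimension is independent of $y$ and at most $d$.

Call $(G,\rho)$ *aligned* if every $U_y$, $y\in\mathbf Q$, contains a polynomial with two properties: some $z_1^j$ with $n<j\le d$ has coefficient $1$, and every monomial of $z_1$-degree at most $n$ has coefficient at most $1/\Lambda_d$ in absolute value.

**Lemma 8.** Let $G:\mathbf Q\to B(0,2)$ have bounded degree, and suppose that $\rho=1$ or that $(G,\rho)$ is aligned. For each $y_0\in\mathbf Q_1$ outside a set of measure $O(1/K)$, there is a polynomial map $\Psi:\mathbf Q\to\mathbf Q$ of bounded degree such that $\Psi(0)=y_0$, the map $K^2\Psi$ is $2$-bi-Lipschitz, and one of the following holds:

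(i) $G\circ\Psi$ is $(\delta^{-\epsilon},\rho)$-good;

(ii) $\rho>\delta^2$ and $(G\circ\Psi,\rho/\Lambda_d)$ is aligned.

*Proof.* Consider the spaces $\{\xi\cdot G(x+K^{-2}\Delta_\rho z)\}$, which depend semialgebraically on $x$. We shall attach to them four bounded semialgebraic objects: the orthogonal projection onto the space, an integer $j$, a unit element $R$, and a unit vector $\omega$. Each is set to zero where undefined. Apply Lemma 7 to these objects, with $m$ large, and take $y_0$ outside the exceptional set.

Replace $G(y)$ by $G(y_0+K^{-2}y)$. The spaces just considered become the $U_y$. On $|y|<K$, the four objects have $i$th derivatives $O(K^{-i})$ for $i\le m$. In particular $j$ is constant.

For a section $y\mapsto R^y\in U_y$ and $e\in\mathbb R^k$, define
$$\nabla_eR=(\Delta_\rho e)\cdot\partial_yR-\partial_eR,$$
where $\partial_e$ acts in $z$. This is again a section. Indeed, if $R^y(z)=\xi(y)\cdot G(y+\Delta_\rho z)$, then $\nabla_e$ differentiates only $\xi(y)$.

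**Step 1: limits of the spaces.** Below, $o(1)$ refers to $\delta\to0$. Uniform statements follow by passing to subsequences, since the relevant Grassmannians are compact.

Apply $\nabla_e$ to the projection of a fixed polynomial onto $U_y$. This shows that every limit $U$ of the spaces $U_y$ is closed under differentiation. Such a space has two properties.

(P1) Its elements have degree at most $\dim U$, since a polynomial has derivatives of every smaller degree. Consequently $|R_{\le d}|\ge|R|/2$ on $U_y$ for small $\delta$.

(P2) Suppose $U$ contains a nonzero polynomial divisible by $(\omega\cdot z)^{n+1}$. Differentiate in directions perpendicular to $\omega$ for as long as the result stays nonzero. This produces a polynomial in $\omega\cdot z$ of degree greater than $n$. Hence $U$ contains $(\omega\cdot z)^i$ for $1\le i\le n+1$. Since $d<2n+2$, this can happen for at most one direction $\pm\omega$.

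If the original pair was aligned, the hypothesis of (P2) holds with $\omega=e_1$. This is because our rescaling multiplies the coefficient of $z_1^j$ by at least $K^{-2d}$, and $K^{2d}/\Lambda_d=o(1)$.

**Step 2: the case $\rho\le\delta^2$.** Let $R\in U_y$ come from $|\xi|\le1/\delta$, with $|R|\ge1$. Its terms involving $z_1$ are $O(\delta)$. Any limit of $R/|R|$ therefore lies in the subspace $U'\subset U$ of polynomials independent of $z_1$.

The space $U'$ is closed under differentiation. By alignment and (P2), $\dim U'\le d-n-1\le n$. By (P1), $|R_{\le n}|\ge|R|/2$ for small $\delta$, so (i) holds. From now on assume $\rho>\delta^2$.

**Step 3: a dimension count.** Let $n<i\le d$. Let $R,R'$ be sections with bounded derivatives up to order $2d$, and suppose $|R_{<i}|+|R'_{<i}|\le\sigma\le1$ throughout the ball. We claim that at each point the smaller singular value $\vartheta$ of the pair $(R_i,R'_i)$ satisfies
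$$\vartheta\lesssim\sigma^{1/(4d)}.\tag{4.1}$$

First, the derivatives of a two-dimensional space of forms of degree $i\ge2$ span at least two dimensions. Otherwise every form in the space would be a multiple of $\ell^i$ for one fixed linear form $\ell$. By induction, the derivatives span at least two dimensions in each degree $1\le l\le i$. By compactness of the Grassmannian, this holds with uniform bounds.

Interpolation shows that the $y$-derivatives of $R_{<i}$ and $R'_{<i}$ up to order $d$ are $O(\sigma^{1/2})$. So for $|\alpha|=i-l$,
$$(\nabla^\alpha R)_{<l}=O(\sigma^{1/2}),\qquad(\nabla^\alpha R)_l=\pm\partial^\alpha R_i+O(\sigma^{1/2}),$$
and likewise for $R'$.

For each $l$, take two linear combinations of these sections, with coefficients $O(1/\vartheta)$, whose main terms in degree $l$ are orthonormal. We obtain $2i>d$ elements of $U_y$, which must be linearly dependent. Pair them with those $2i$ orthonormal forms. The resulting singular matrix has entries $O(1/\vartheta)$. Up to errors $O(\sigma^{1/2}/\vartheta)$, it is block triangular with identity diagonal blocks. Expanding its determinant gives $1\lesssim\sigma^{1/2}\vartheta^{-2i}$, which proves (4.1).

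**Step 4: a family that varies in only one direction.** If $|R|\le\Lambda_n(|R_{\le n}|+\tau(R_{n+1}))$ on $U_y$, put $j=0$; then (i) holds. Otherwise let $j\in[n+1,d]$ be least such that
$$|R_{\le j}|\ge|R|/\Lambda_j\quad\text{on }U_y.\tag{4.2}$$
It exists by (P1). Write $\Lambda=\Lambda_j$ and $\sigma=\Lambda^{-A}$. We can choose a unit element $R\in U_y$ with $|R_{<j}|\le\sigma$, and also with $\tau(R_j)\le\sigma$ if $j=n+1$. Then $|R_j|\gtrsim1/\Lambda$. Let $\omega$ be a unit vector maximizing $|\partial_\omega R_j|$. This completes the list of semialgebraic objects.

Below, $c_d$ denotes varying positive exponents that depend only on $d$. If $j\ge n+2$, apply (4.1) with $i=j-1$ to pairs $\nabla_eR,\nabla_{e'}R$. This gives $\tau(R_j)\lesssim\sigma^{c_d}$. If $j=n+1$, that bound holds by the choice of $R$.

For a fixed unit vector $e$, put $Y=e-(e\cdot\omega)\omega$ and $R'=\nabla_YR$. Then $|R'_{<j}|\lesssim\sigma^{c_d}$. Apply (4.1) with $i=j$ to $R,R'$. At each point it gives $|R'_j-bR_j|\lesssim\Lambda\sigma^{c_d}$ for some $|b|\lesssim\Lambda$. By (4.2), $|R'-bR|\lesssim\Lambda^2\sigma^{c_d}$.

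Put $\eta=\Lambda^{-3d}$, so that $\eta\ge\delta$. For $A$ large in terms of $d$, we have shown
$$\nabla_eR=bR+O(\eta)\quad(e\perp\omega,\ |e|\lesssim1),\qquad R_j=b'(\omega\cdot z)^j+O(\eta).\tag{4.3}$$
Here $|b'|\gtrsim1/\Lambda$, and $b=O(1)$ because $|R|=1$ and $\nabla_eR$ is bounded.

In any limit, (4.3) makes $R$ an eigenvector of the nilpotent operator $\partial_e$, for each $e\perp\omega$. Also $R_{\le n}=0$ in the limit. So the limit is a polynomial in $\omega\cdot z$ divisible by $(\omega\cdot z)^{n+1}$.

In the aligned case, (P2) therefore gives $\omega=\pm e_1+o(1)$. If $\rho=1$, we arrange the same on $|y|\lesssim1$ by rotating the coordinates.

**Step 5: straightening.** Put $\mathbf a=-\omega'/\omega_1$. For $y=(y_1,y')\in\mathbf Q$, solve
$$\dot T(s)=\rho\,\mathbf a(T(s),sy')\cdot y',\qquad T(0)=y_1,$$
and write $T(1)=y_1+\rho g(y)$. Then $g(0)=0$, $\nabla g=o(1)$, and the $i$th derivatives of $g$ are $O(K^{1-i})$. So a Taylor polynomial $\tilde g$ of bounded degree approximates $g$ within $\delta$. Put $\Psi_1(y)=(y_1+\rho\tilde g(y),y')$. Let $\Psi$ be its composition with the rescaling and rotation already made.

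Along the curve $Y(s)=(T(s),sy')$, write $R^{Y(s)}(z)=P_s(Y(s)+\Delta_\rho z)$, with $P_s=\xi(s)\cdot G$. The velocity is $\Delta_\rho e$ with $e\perp\omega$. Thus (4.3) says that
$$\dot P_s=b(s)P_s+O(\eta).$$
Here errors are measured in the norms $|P(Y(s)+\Delta_\rho\,\cdot)|$, which are comparable for $0\le s\le1$. Integrating gives $P_0=b''P_1+O(\eta)$ with $b''\asymp1$.

It follows that $\tilde R(z)=P_0\circ\Psi_1(y+\Delta_\rho z)$ has $|\tilde R_{<j}|\lesssim\eta$, and that its coefficient of $z_1^j$ has size $\gtrsim1/\Lambda$.

The polynomial $P_0$ depends only on $y_1$. For fixed $y_1$, the functions
$$\nabla_{y'}(P_0\circ\Psi_1),\qquad\rho^i\partial_1^i(P_0\circ\Psi_1)\quad(1\le i\le n)$$
are therefore $O(\eta)$ for all $y'\in[-2,2]^{k-1}$. They are polynomials in $y'$ of bounded degree, so their $y'$-derivatives are also $O(\eta)$. Hence every monomial of $\tilde R$ of $z_1$-degree at most $n$ has coefficient $O(\eta)$.

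Replacing $\rho$ by $\rho/\Lambda_d$ does not increase these coefficients, and leaves the coefficient of $z_1^j$ of size $\gtrsim\Lambda^{-d-1}$. Since $\eta\Lambda^{d+1}=o(1/\Lambda_d)$, (ii) holds. ∎

Call a polynomial map $\Phi:\mathbf Q\to S$ a *good chart* for $\Gamma:S\to B(0,1)$ if
$$\delta^\epsilon|y-\tilde y|\le|\Phi(y)-\Phi(\tilde y)|\le|y-\tilde y|$$
and $|\Gamma\circ\Phi-G|\le\delta$ for some $(\delta^{-\epsilon},\rho)$-good $G$ with $\delta^3\le\rho\le1$.

**Proposition 9.** Let $S\subset[0,1]^k$ and $\Gamma$ be semialgebraic of bounded complexity. There is a semialgebraic set $Z\subset S$ of bounded complexity, with $|Z|\lesssim\delta^c$, such that $S\setminus Z$ is covered by $O(\delta^{-k\epsilon})$ sets $\Phi(\mathbf Q_1)$. Each $\Phi$ is a good chart, and $\Phi,G$ have bounded degree.

*Proof.* Apply Lemma 7 to $\mathbf 1_S$ and to $\Gamma$, extended by zero. For $y_0\in S$ outside a set of measure $O(1/K)$, the map $y\mapsto y_0+K^{-2}y$ takes $\mathbf Q$ into $S$, and Taylor's theorem approximates $\Gamma$ within $\delta$ on this chart.

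Start with $\rho=1$ and apply Lemma 8 repeatedly, stopping when (i) occurs. Each occurrence of (ii) divides $\rho$ by $\Lambda_d$, so at most $m_0$ maps are composed. The compositions are good charts, by the choice of $K$.

At each stage, use a maximal $K^{-2}/4$-separated set of nonexceptional centres. The images of $\frac12\mathbf Q_1$ cover the nonexceptional points with bounded overlap, and each Jacobian is comparable to a constant. So the final images of $\frac12\mathbf Q_1$ cover $S$ except for a set of measure $O(1/K)$.

Let $D$ bound all degrees that occur. Let $Z$ be the set of $x\in S$ for which no good chart with degrees at most $D$ has $B(x,\delta^\epsilon/2)\subset\Phi(\mathbf Q_1)$. This is a first-order definition, so $Z$ has bounded complexity. We have just shown that $|Z|\lesssim1/K$. A maximal $\delta^\epsilon/2$-separated subset of $S\setminus Z$ supplies the cover. ∎

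## 5. Proofs of Proposition 4 and Theorem 1

*Proof of Proposition 4.* Let $\nu=a\Gamma_*(\mathrm{Leb}|_S)$ be admissible, and apply Proposition 9. A good chart has Jacobian between $\delta^{k\epsilon}$ and $1$. Hence $a\delta^{k\epsilon}G_*(\mathrm{Leb}|_{\mathbf Q})$ satisfies (2.2) up to a constant. By Proposition 5, the part of $\nu$ coming from $S\setminus Z$ has
$$\mathcal N_\delta\lesssim\delta^{-\mathfrak e/2-(2k+6)\epsilon}.$$

Put $\vartheta=\delta^{c/(2k)}$, so that $|Z|\le\vartheta^k$. Then $Z$ is covered by boundedly many sets
$$g(y_1,\dots,y_{i-1})\le y_i\le g(y_1,\dots,y_{i-1})+\vartheta,$$
with $g$ semialgebraic. To see this, first take the points whose $y_k$-fibre has measure at most $\vartheta$. The other points project to a set of measure at most $\vartheta^{k-1}$, and we use induction on $k$.

Substitute $y_i=g+\vartheta z_i$. The part of $\nu$ coming from $Z$ becomes a bounded sum of admissible measures, with the same $k$ and with $a$ replaced by $a\vartheta$.

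Repeat the argument. Since $c$ is independent of complexity, after $\lceil2k/c\rceil$ rounds the weight is at most $\delta$, and (2.1) applies. Thus $\mathcal N_\delta(\nu)\lesssim\delta^{-\mathfrak e/2-(2k+6)\epsilon}$. For each $k$, the number $\epsilon$ is arbitrary. Hence $\mathfrak e\le\mathfrak e/2$, and so $\mathfrak e=0$. ∎

*Proof of Theorem 1.* By a partition of unity, assume that $\mu$ is carried by a graph $(y,\phi(y))$ with smooth density $\psi(y)\ge0$. Put $p_0=\max\{1/\gamma,n\}$, and let $f_\lambda$ denote a Littlewood–Paley piece with $\lambda\ge1$.

**The estimate at $p_0$.** Put $\delta=1/\lambda$, and divide the domain into cubes of side $\delta^\epsilon$. On each cube, Taylor's theorem gives polynomials of degree $O(1/\epsilon)$ with $|\tilde\phi-\phi|\le\delta$ and $\psi\le\tilde\psi\le\psi+\delta$.

The corresponding graph measure satisfies the slab condition with exponent $1/p_0$ for $h\ge\delta$. It is the image of Lebesgue measure on $\{(y,v):0\le v\le\tilde\psi(y)\}$, so it is admissible after fixed normalizations. Summing Proposition 4 over the cubes and renaming $\epsilon$ gives $\mathcal N_\delta(\mu)\lesssim_\epsilon\delta^{-\epsilon}$. Since $|(\mathbf 1_E)_\lambda|\lesssim\varphi_\delta*\mathbf 1_E$,
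$$\|M_\mu(\mathbf 1_E)_\lambda\|_{p_0}\lesssim_\epsilon\lambda^\epsilon|E|^{1/p_0}.\tag{5.1}$$

**A gain at a large exponent.** We use local smoothing for plane curves [MSS]. For curvature bounded below, the averages map $L^4(\mathbb R^2)$ to $L^4(\mathbb R^2\times[1,2])$ with norm $O(\Lambda^{-1/4-c_0})$ at frequency $\Lambda$. Here $c_0>0$ is absolute, and the bound is uniform over bounded smooth families.

As in [So], this has the following consequence. Let $\sigma$ be a smooth measure on a graph with $|\partial_1^2\phi|\gtrsim1$, translated by $x_0$. If $\hat f$ vanishes on $|\xi|<\Lambda$, then
$$\|M_\sigma f\|_4\lesssim(1+|x_0|)^{1/4}\Lambda^{-c_0}\|f\|_4.\tag{5.2}$$
Indeed, frequencies with $|\xi_d|\ll|\xi|$ are nonstationary. For the others, freeze all parameters except $y_1$ and apply the planar estimate. The translation preserves the space-time norm and multiplies the bound for the $t$-derivative by $1+|x_0|$. Sobolev embedding in $t$ gives (5.2).

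Partition $\mu$ smoothly into pieces of radius $r=c\lambda^{-\eta}$, with $c,\eta$ small. Consider a piece with $|\nabla^2\phi|\ge\lambda^{-\eta}$ at its centre. A linear map with inverse of norm $O(\lambda^{3\eta})$ identifies it with $r^{d-1}$ times a measure as in (5.2). So these pieces together have $L^4$ norm $O(\lambda^{3\eta/4-c_0(1-3\eta)})$ at frequency $\lambda$. Fix $\eta$ so that this power is negative. Interpolation with $L^\infty$ gives a gain for every finite $p\ge4$.

The other pieces lie in $\{|\nabla^2\phi|\lesssim\lambda^{-\eta}\}$. This set has $\mu$-measure $O(\lambda^{-c_1})$ for some $c_1>0$. To see this, use cubes of side $\lambda^{-\gamma\eta/(4d)}$.

- If $\sup|\nabla^2\phi|\le\lambda^{-\eta/2}$ on a cube, its graph lies in a slab of width $O(\lambda^{-\eta/2})$. Such cubes have total mass $O(\lambda^{-\gamma\eta/4})$.
- On any other cube, approximate $\nabla^2\phi$ within $1/\lambda$ by a polynomial of bounded degree $D$. The polynomial sublevel set estimate bounds the relative measure of our set by $O(\lambda^{-\eta/(2D)})$.

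As in (2.1), these pieces have $L^p$ norm $O(\lambda^{1/p-c_1})$. Thus for every sufficiently large $p_1$ there is $c_2>0$ with
$$\|M_\mu f_\lambda\|_{p_1}\lesssim\lambda^{-c_2}\|f\|_{p_1}.$$

**Conclusion.** Interpolation with (5.1) gives $\|M_\mu f_\lambda\|_p\lesssim\lambda^{-c(p)}\|f\|_p$, with $c(p)>0$, for $p_0<p<\infty$. The passage to all $t>0$ is the standard one [B]. Rescale each range $t\in[2^j,2^{j+1}]$, use $\sum_j\|f_{2^{-j}\lambda}\|_p^p\lesssim\|f\|_p^p$ for $p\ge2$, and sum over dyadic $\lambda$. The low frequencies are controlled by the Hardy–Littlewood maximal function. ∎

## 6. Necessity and the counterexample

Suppose $\mathcal M_\mu$ is bounded on $L^p$. Test it on the indicator of $\{|x|\le C,\ |\omega\cdot x|\le2h\}$, at points with $\omega\cdot x=tc$ for some $t\in[1,2]$. For $|c|\asymp1$ these points fill a set of measure $\gtrsim1$, so
$$\mu\{|\omega\cdot x-c|\le h\}\lesssim h^{1/p}\quad\text{uniformly in }\omega\text{ and }|c|\asymp1.\tag{6.1}$$

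*Proof of Corollary 3.* By transversality, slabs with $|c|$ and $h$ small cross the support of $\mu$ at an angle bounded below, so they have measure $O(h)$. Together with (6.1), this gives (S$_{1/p}$). Theorem 1 completes part 1.

For part 2, necessity of the integrability condition is due to Iosevich and Sawyer; see [G2, §1.3]. Conversely, let $g_x$ be the supremum of the exponents $s$ for which $\operatorname{dist}(\cdot,x+T_x\Sigma)^{-s}$ is integrable near $x$. For analytic surfaces this supremum is not attained, so the condition gives $g_x>1/p$. By [G2, Theorem 1.3], smooth measures supported near $x$ satisfy (F$_\gamma$) for every $\gamma<\min\{g_x,1/d\}$. Choose such a $\gamma>1/p$, and apply Theorem 1 and a partition of unity. ∎

Conjecture B tests one hyperplane at a time, whereas (6.1) is uniform. The following example separates the two conditions. It realizes, by *linear* perturbations, an instability of the kind discovered by Varchenko [V].

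*Proof of Theorem 2.* For $y\in\mathbb R^{15}$ and $z\in\mathbb R^2$, put
$$\phi(y,z)=|y|^{44}+u_1^{20}+u_2^{10},\qquad u_1=z_1-|y|^2,\quad u_2=z_2-|y|^4.$$
Let $\Sigma\subset\mathbb R^{18}$ be the graph of $1+\phi$ over a small ball about the origin. It is transversal. Take $\psi>0$ at the point above the origin. The change of variables $(y,z)\mapsto(y,u)$ preserves measure. Put
$$\gamma_0=\frac{15}{44}+\frac3{20}=\frac{27}{55}<\frac12,\qquad\gamma_1=\frac{226}{663}+\frac3{20}.$$
Since $226\cdot44=9944<9945=15\cdot663$, we have $\gamma_1<\gamma_0$.

*The integrability condition holds for $p>1/\gamma_0$.* If the Hessian of $\phi$ vanishes, the entries $\partial_{z_i}^2\phi$ force $u=0$. The Hessian then equals that of $|y|^{44}$, so $y=0$ and $z=0$.

Let $\ell$ be affine. At every point, some derivative of $\phi-\ell$ of order at most two is nonzero, unless the point is the origin and $\ell=0$. Apart from that case, $|\phi-\ell|^{-1/p}$ is locally integrable for $p>2$. In that case, scaling in $(y,u)$ gives $|\{\phi\le h\}|=Ch^{\gamma_0}$, so $\phi^{-1/p}$ is locally integrable for $1/p<\gamma_0$. Vertical hyperplanes cross $\Sigma$ transversally and cause no difficulty.

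*The maximal operator is unbounded for $p<1/\gamma_1$.* Put $s=|y|^2$, and let $r$ be small. Taylor expansion at $r^2$ gives, for $s\asymp r^2$,
$$s^{22}=c_0+c_1s+c_2s^2+O(r^{38}|s-r^2|^3),\qquad|c_i|\lesssim r^{44-2i}.$$
Therefore
$$\phi-c_0-c_1z_1-c_2z_2=O(r^{38}|s-r^2|^3)+(u_1^{20}-c_1u_1)+(u_2^{10}-c_2u_2).$$
Take $h=r^{44+1/5}$, and consider the set
$$|s-r^2|\le r^{2+1/15},\qquad|u_1|\le h^{1/20},\qquad|u_2|\le h^{1/10}.$$
On this set every term on the right is $O(h)$. In particular, $|c_1u_1|\lesssim r^{44.21}$ and $|c_2u_2|\lesssim r^{44.42}$.

So the graph over this set lies in a slab of width $O(h)$ at distance $\asymp1$ from the origin. Its measure is comparable to
$$r^{15+1/15}h^{3/20}=h^{\gamma_1}.$$
As $r\to0$, this contradicts (6.1) if $1/p>\gamma_1$.

Conjecture B therefore fails for every $p$ with $1/\gamma_0<p<1/\gamma_1$, and all such $p$ exceed $2$. Adding variables on which $\phi$ does not depend gives the same conclusion for every $d>18$. ∎

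## References

[B] J. Bourgain, *Averages in the plane over convex curves and maximal operators*, J. Analyse Math. 47 (1986).

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[BDG] J. Bourgain, C. Demeter, L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. 184 (2016).

[EKL] L. Ein, O. Küchle, R. Lazarsfeld, *Local positivity of ample line bundles*, J. Differential Geom. 42 (1995).

[G1] M. Greenblatt, *Convexity, Fourier transforms, and lattice point discrepancy*, arXiv preprint, 2024.

[G2] M. Greenblatt, *Fourier transforms of indicator functions, lattice point discrepancy, and the stability of integrals*, arXiv:1810.10507.

[G3] M. Greenblatt, *Maximal averages over hypersurfaces and the Newton polyhedron*, arXiv:1002.0109.

[GIOW] L. Guth, A. Iosevich, Y. Ou, H. Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020).

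[GOS] S. Gan, C. Oh, J. Shin, *Sharp helical maximal estimates in all dimensions*, arXiv:2610.37250.

[I] A. Iosevich, *Maximal operators associated to families of flat curves in the plane*, Duke Math. J. 76 (1994).

[IKM] I. Ikromov, M. Kempe, D. Müller, *Estimates for maximal functions associated with hypersurfaces in $\mathbb R^3$ and related problems of harmonic analysis*, Acta Math. 204 (2010).

[IS] A. Iosevich, E. Sawyer, *Maximal averages over surfaces*, Adv. Math. 132 (1997).

[IT] I. Ikromov, G. Toshpulatov, *Sharp estimates for the Fourier transform of surface-carried measures and maximal operators associated with hypersurfaces in $\mathbb R^4$ with vanishing Gaussian curvature*, arXiv:2602.18163.

[IU] I. Ikromov, S. Usmanov, *On boundedness of maximal operators associated with hypersurfaces*, J. Math. Sci. 264 (2022).

[MSS] G. Mockenhaupt, A. Seeger, C. Sogge, *Wave front sets, local smoothing and Bourgain's circular maximal theorem*, Ann. of Math. 136 (1992).

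[O] S. Oh, *Maximal estimates for averages over degenerate hypersurfaces*, arXiv:2501.00858.

[PS] M. Pramanik, A. Seeger, *$L^p$ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. 129 (2007).

[So] C. Sogge, *Maximal operators associated to hypersurfaces with one nonvanishing principal curvature*, in Fourier Analysis and Partial Differential Equations, CRC Press, 1995.

[V] A. Varchenko, *Newton polyhedra and estimation of oscillating integrals*, Funct. Anal. Appl. 10 (1976).

[W] R. Wongkew, *Volumes of tubular neighbourhoods of real algebraic varieties*, Pacific J. Math. 159 (1993).
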